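# Fusion relations and the number of clusters per site in critical site percolation on the triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean number of clusters per site in critical site percolation on the triangular lattice is
$$n_c=\frac5{96}-\frac{\sqrt3}{16\pi}=0.01762527736947\ldots$$
We also obtain this density on the cylinder of any circumference $N\ge2$. It equals $\frac1{32}(1-R_N+9N^{-2})$, where $R_N$ is the effective resistance between second neighbours on the $N\times N$ triangular torus. The proof expands the fusion relation of the dilute $A_2^{(2)}$ loop model to first order around the root of unity $\lambda=\pi/3$. At this order the relation closes into a linear functional equation, which we solve at finite size. No assumption on Bethe roots or analyticity strips is needed.

**Keywords:** site percolation, cluster density, dilute loop models, fusion relations, effective resistance.

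## 1 Introduction

The mean number of clusters per site plays the role of a free energy in percolation. Sykes and Essam [1] used it to locate critical points, and Grimmett [2] proved that it is well defined. For bond percolation, its critical value is known from the solution of the Potts model. Temperley and Lieb [3] treated the square lattice, and Baxter, Temperley and Ashley [4] the triangular and hexagonal lattices. Ziff, Finch and Adamchik [5] reduced these results to algebraic numbers. More recently, Povolotsky [6] computed the bond densities on square-lattice cylinders by differentiating a transfer matrix eigenvalue at the stochastic point of the dense loop model.

Site percolation on the triangular lattice is the model for which conformal invariance was first proved [7], yet its critical cluster density $n_c$ has been known only numerically. The matching relation of [1] fixes the derivative of the density at $p=\frac12$, but not its value. Estimates go back to Domb and Pearce [8]. The most precise one is
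$$n_c=0.017625277368(2). \tag{1.1}$$
It was obtained from a series of order 69 by Mertens, Jensen and Ziff [9], who asked for an exact result.

The interfaces of this model are the loops of the dilute $A_2^{(2)}$ model of Nienhuis [10] at crossing parameter $\lambda=\pi/3$, see [11]. The bulk free energy of the loop model was calculated by Baxter [12] and by Warnaar, Batchelor and Nienhuis [13], under assumptions on the position of the Bethe roots. Differentiating their formula gives a way to guess $n_c$, although we have not seen this done. The fusion hierarchy of the model is, in contrast, rigorous. It was constructed on the cylinder by Morin-Duchesne and Pearce [14] and on the strip by Boileau, Morin-Duchesne and Saint-Aubin [15]. Its specialisation to $\lambda=\pi/3$ was used in [16] to study the conformal spectra of site percolation.

Our method comes from the proof of the closure relation in [15], which develops a polynomial argument from [14]. At a root of unity, a certain combination of fused transfer matrices is invariant under a shift of the spectral parameter. The shift carries its apparent poles to regular points. What remains is a Laurent polynomial, fixed by a few evaluations and by the braid limit. The closure relation itself cannot count clusters, because counting them requires varying the loop weight and hence leaving the root of unity. We show that the mechanism of its proof survives to first order in $\lambda-\pi/3$.

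In this paper, we use this observation to prove that
$$n_c=\frac5{96}-\frac{\sqrt3}{16\pi},\qquad n_N=\frac{1-R_N}{32}+\frac9{32N^2}. \tag{1.2}$$
Here $n_N$ is the density on the cylinder of circumference $N\geq 2$, and $R_N$ is the resistance between second neighbours on the $N\times N$ triangular torus with unit resistors. The first value agrees with (1.1) within its stated error. Unlike the bond densities, it is transcendental.

The paper is organised as follows. Section 2 defines the densities and the loop model. Section 3 recalls the transfer matrices and expresses the densities as derivatives of one eigenvalue. Section 4 computes these derivatives. Section 5 deduces (1.2), an exact connection probability and the finite-size expansion. Section 6 contains final remarks. Two known diagrammatic identities are rederived in Appendix A.

## 2 Site percolation and the dilute loop model

### 2.1 Clusters and loops

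We realise the triangular lattice as $\mathbb Z^2$ with edges along $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. The second neighbours of the origin are $\pm(1,-1)$, $\pm(2,1)$ and $\pm(1,2)$. The sites are coloured black or white, independently and with probability $\frac12$. A *cluster* is a connected component of black sites. If $\mathcal C$ denotes the cluster of the origin, we set
$$n_c=\sum_{k\ge1}\frac1k\,\mathbb P(|\mathcal C|=k). \tag{2.1}$$
The same formula on the cylinder $\mathbb Z_N\times\mathbb Z$ defines $n_N$. We take $N\ge2$ throughout.

In a finite graph, the number of clusters is the sum over black sites of the inverse cluster size. Clusters with more than $K$ sites contribute at most $1/K$ per site. Whether a site lies in a cluster of size $k\le K$ depends only on the sites within distance $K$. Sending the system size and then $K$ to infinity shows that $n_c$ and $n_N$ are the limiting mean numbers of clusters per site in large boxes and long cylinders. It also shows that
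$$\lim_{N\to\infty}n_N=n_c. \tag{2.2}$$

Consider $M+1$ consecutive rows of the cylinder, with the top row white and the others random. The interfaces between the colours are closed loops, together with at most $N/2$ arcs that end on the bottom boundary. Let $\mathcal L$ and $\tilde{\mathcal L}$ be the numbers of contractible and non-contractible loops, and put
$$\nu_N=\lim_{M\to\infty}\frac{\mathbb E\mathcal L}{NM},\qquad \tilde\nu_N=\lim_{M\to\infty}\frac{\mathbb E\tilde{\mathcal L}}{NM}.$$
The existence of these limits is shown in Section 3.3. Each interface separates the cylinder, so there are $\mathcal L+\tilde{\mathcal L}+O(N)$ monochromatic components. By symmetry, half of them are black on average, up to $O(N)$. Therefore
$$n_N=\tfrac12(\nu_N+\tilde\nu_N). \tag{2.3}$$

### 2.2 The face operator

A tile is a square with one node on each edge. Each node is either vacant or joined to another node by a loop segment, and segments do not cross. The face operator with spectral parameter $u$ is the sum of the nine tiles, with the following weights in the normalisation of [15].

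| Tiles | Loop segments | Weight |
|---|---|---|
| 1 | none | $\rho_1=\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u)$ |
| 2, 3 | one arc, around the NW or SE corner | $\rho_{2,3}=\sin2\lambda\sin(3\lambda-u)$ |
| 4, 5 | one arc, around the SW or NE corner | $\rho_{4,5}=\sin2\lambda\sin u$ |
| 6, 7 | one segment, vertical or horizontal | $\rho_{6,7}=\sin u\sin(3\lambda-u)$ |
| 8 | arcs around the NW and SE corners | $\rho_8=\sin(2\lambda-u)\sin(3\lambda-u)$ |
| 9 | arcs around the SW and NE corners | $\rho_9=-\sin u\sin(\lambda-u)$ |

When tiles are glued, a segment that meets a vacancy gives zero. Contractible loops have weight $\beta=-2\cos4\lambda$, and non-contractible loops have a free weight $\alpha$.

At $u=\lambda$, tile 9 is absent and
$$\rho_1=2\sin^22\lambda\cos\lambda,\qquad \rho_{2,3}=x\rho_1,\qquad \rho_4=\dots=\rho_8=x^2\rho_1,\qquad x=\frac1{2\cos\lambda}. \tag{2.4}$$
Place the sites of the triangular lattice at the corners of the tiles. The eight remaining tiles are then the interface configurations of a square with its SW–NE diagonal. The power of $x$ counts the triangles that are not monochromatic. At the *percolation point* $(\lambda,\alpha)=(\pi/3,1)$, we have $x=\beta=\alpha=1$.

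## 3 Commuting transfer matrices

### 3.1 Fundamental transfer matrix

A *link state* is a set of non-crossing arcs on a half-infinite cylinder, taken up to isotopy, that pairs some of the $N$ nodes of its lower boundary. Let $\mathsf W_N$ be the finite-dimensional space spanned by the link states. The transfer matrix $T(u)$ acts on $\mathsf W_N$ by attaching below a periodic row of face operators with parameters $u-\xi_1,\dots,u-\xi_N$. The $\xi_j$ are the inhomogeneities. For any function $g$ we write $g_k(u)=g(u+k\lambda)$, and we define
$$f(u)=\prod_{j=1}^N\sin(u-\xi_j).$$

A periodic row contains an even number of the tiles 2 to 5. Hence $T(u+\pi)=T(u)$, and $T(u)$ is a Laurent polynomial in $e^{2iu}$ with exponents between $-N$ and $N$. We use three further properties, all from [14]. The first is the commutativity $[T(u),T(v)]=0$, which follows from the Yang–Baxter equation. The second is the *fusion relation*
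$$T_0T_2=(-1)^Nf_{-3}f_2\,T_1\qquad\text{at }u=\xi_j\text{ and at }u=\xi_j+\lambda. \tag{3.1}$$
The third is the *braid limit*: the two extreme terms of $T(u)$ on $\mathsf W_N$ are
$$(1+\alpha)\,4^{-N}\prod_{j=1}^Ne^{\pm i(2u-2\xi_j-3\lambda)}\;I. \tag{3.2}$$
Appendix A rederives (3.1) and (3.2) in our normalisation.

### 3.2 The groundstate eigenvalue

We define
$$a(u)=\prod_{j=1}^N\Big(\sin(u-\xi_j)+\tfrac{\sqrt3}2\Big),\qquad b(u)=\prod_{j=1}^N\Big(\sin(u-\xi_j)-\tfrac{\sqrt3}2\Big).$$

**Lemma 3.1.** *For $(\lambda,\alpha,\xi)$ in a complex neighbourhood of $(\pi/3,1,0)$, the matrices $T(u)$ have a common eigenvector whose eigenvalue $\Lambda(u)$ is holomorphic in all variables. For $u$ near $\pi/3$, this eigenvalue is simple and strictly dominant. At the percolation point,*
$$\Lambda=f\,(a+b). \tag{3.3}$$

*Proof.* Let $\langle1|$ be the covector equal to $1$ on every link state, and work first at the percolation point. There, for a face with parameter $v$,
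$$\rho_1=\rho_6=\rho_7=\rho_8+\rho_9=\sin^2v,\qquad \rho_2=\dots=\rho_5=\tfrac{\sqrt3}2\sin v.$$
Fix the occupations of the top, left and right nodes of a face and sum over the compatible tiles. The result is $\sin^2v$ if the left and right occupations agree, and $\frac{\sqrt3}2\sin v$ otherwise. It does not depend on the top node. These $2\times2$ matrices have common eigenvectors, with eigenvalues $\sin v\,(\sin v\pm\frac{\sqrt3}2)$. Taking the trace of their product around the row gives $\langle1|T(u)=f(a+b)\langle1|$.

For $\xi=0$, the matrix $(2/3)^NT(\pi/3)$ is therefore stochastic. It sends every link state to the empty one with positive probability, since the new row of sites may be monochromatic. Its eigenvalue $1$ is thus algebraically simple, and all others have smaller modulus. For nearby parameters, the corresponding spectral projector $\Pi$ of $T(\pi/3)$ has rank one and is holomorphic. It commutes with every $T(u)$, so $T(u)\Pi=\Lambda(u)\Pi$ with $\Lambda(u)=\operatorname{tr}T(u)\Pi$. Dominance persists by continuity. At the percolation point and for small $\xi$, the covector $\langle1|$ belongs to this isolated eigenvalue, which gives (3.3). ∎

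The eigenvalue $\Lambda$ inherits the periodicity, the degree and the properties (3.1) and (3.2) of $T$.

### 3.3 Loop densities as derivatives

Set $\xi=0$ and let $|\varnothing\rangle$ be the empty link state. By (2.4),
$$\rho_1(\lambda)^{-NM}\langle1|T(\lambda)^M|\varnothing\rangle=\sum x^{\mathcal N}\beta^{\mathcal L}\alpha^{\tilde{\mathcal L}}.$$
The sum runs over the colourings of Section 2.1, and $\mathcal N$ is the number of non-monochromatic triangles. We have $\langle1|\Pi|\varnothing\rangle=1$ at the percolation point. Hence $M^{-1}$ times the logarithm of this sum converges to $\log\big(\Lambda(\lambda)/\rho_1(\lambda)^N\big)$, uniformly in a complex neighbourhood of that point. The derivatives converge as well.

At the percolation point, $\mathbb E\mathcal N=\frac32NM+O(N)$, $dx/d\lambda=\sqrt3$ and $d\beta/d\lambda=-4\sqrt3$. The limits $\nu_N$ and $\tilde\nu_N$ therefore exist and satisfy
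$$\tilde\nu_N=\frac1N\,\partial_\alpha\log\Lambda(\tfrac\pi3),\qquad \frac{3\sqrt3}2-4\sqrt3\,\nu_N=\frac1N\frac{d}{d\lambda}\log\frac{\Lambda(\lambda)}{\rho_1(\lambda)^N}. \tag{3.4}$$
The total derivative acts on both the crossing parameter and the spectral parameter $u=\lambda$.

## 4 Closure to first order around $\lambda=\pi/3$

### 4.1 Results and skeleton of the proof

Except in Section 4.2, all functions are evaluated at the percolation point once the derivatives have been taken. Thus $g_k(u)=g(u+k\pi/3)$. We define
$$d=a-b,\qquad q=\frac ba,\qquad C=\frac{a+b}{a-b},\qquad \ell=\sum_j\cot(u-\xi_j),\qquad \tau=\sum_j\frac1{\sin(u-\xi_j)}.$$
They satisfy $\ell_3=\ell$, $\tau_3=-\tau$ and $C_3=-C$, because $a_3=(-1)^Nb$. The factorisation $\sin v+\frac{\sqrt3}2=2\sin(\frac v2+\frac\pi6)\sin(\frac v2+\frac\pi3)$ gives
$$ab=f_1f_{-1},\qquad a_0a_2=f_1a_1,\qquad b_0b_2=f_1b_1,\qquad q_1=q_0q_2, \tag{4.1}$$
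$$\frac{a'}a=\frac{\ell_1+\ell_2}2+\frac{\tau_1+\tau_2}2,\qquad \frac{b'}b=\frac{\ell_1+\ell_2}2-\frac{\tau_1+\tau_2}2. \tag{4.2}$$

For $\xi=0$, the function $d$ is a Laurent polynomial in $e^{iu}$ with extreme exponents $\pm(N-1)$. Its zeros are simple. Modulo $\pi$, they are
$$\zeta_k=iy_k,\qquad \sinh y_k=\tfrac{\sqrt3}2\cot\theta_k,\qquad \theta_k=\frac{\pi k}N,\qquad k=1,\dots,N-1. \tag{4.3}$$
For small $\xi$ the degree is unchanged, and we denote by $\zeta_k$ the nearby simple zeros. They stay close to the imaginary axis, so $d_0$, $d_1$ and $d_2$ have disjoint sets of zeros.

Finally, we introduce
$$D=\partial_\lambda+\tfrac32\partial_u,\qquad \psi=D\log\Lambda,\qquad \tilde\psi=\partial_\alpha\log\Lambda.$$

**Theorem 4.1.** *For $N\ge2$ and $\xi=0$,*
$$C\tilde\psi=\frac{\sin u}{\sqrt3\,N}, \tag{4.4}$$
$$C\psi=(\ell_2-\ell_1)\,C-\tfrac32\tau_0-\tau_1+\tau_2+\frac32\sum_{k=1}^{N-1}\frac{C_1(\zeta_k)}{\sin(u-\zeta_k)}. \tag{4.5}$$

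For the proof, we take the $\xi_j$ small and pairwise distinct, with $d(\xi_j)\ne0$ for all $j$. Such choices accumulate at $\xi=0$, because $q(\xi_j)$ is a non-constant analytic function of $\xi$. We study
$$\sigma=C\psi=\frac{D\Lambda}{fd},\qquad \tilde\sigma=C\tilde\psi=\frac{\partial_\alpha\Lambda}{fd}.$$
Both functions change sign under $u\mapsto u+\pi$ and are $O(e^{|\operatorname{Im}u|})$ at infinity. Modulo $\pi$, they have at most simple poles at the points $\xi_j$ and $\zeta_k$. The combinations
$$\Sigma=\sigma_0-\sigma_1+\sigma_2,\qquad \tilde\Sigma=\tilde\sigma_0-\tilde\sigma_1+\tilde\sigma_2$$
change sign under the shorter shift $u\mapsto u+\pi/3$. This is the symmetry that closes the equations.

The proof has four steps. Section 4.2 puts the fusion relation in a form that can be differentiated at $\lambda=\pi/3$. Section 4.3 deduces the behaviour of $\Sigma$ and $\tilde\Sigma$ at the points $\xi_j$. Section 4.4 uses the shift symmetry to determine these two functions everywhere. Section 4.5 recovers $\sigma$ and $\tilde\sigma$ from their poles and the braid limit.

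### 4.2 Cancellation of poles

Here $\lambda$ and $\alpha$ vary near the percolation point. We set
$$X^+=(-1)^Nf_{-3}f_2\,\frac{\Lambda_1}{\Lambda_2},\qquad X^-=(-1)^Nf_0f_{-5}\,\frac{\Lambda_{-1}}{\Lambda_{-2}}.$$

**Lemma 4.2.** *The function*
$$G=\frac{\Lambda_0-X^+-X^-}{f_0f_{-3}} \tag{4.6}$$
*is jointly holomorphic in $(u,\lambda,\alpha)$ near $(\xi_j,\pi/3,1)$.*

*Proof.* By (3.3), $\Lambda_{\pm2}$ is close to $(3/2)^N$ at this point, so the numerator is holomorphic. Locally, the denominator is a non-vanishing function times $(u-\xi_j)(u-\xi_j-3\lambda+\pi)$.

At $u=\xi_j$ we have $X^-=0$, and $\Lambda_0=X^+$ by the first case of (3.1). At $u=\xi_j+3\lambda$ we have $X^+=0$. The second case of (3.1) reads there $\Lambda_{-2}\Lambda_0=(-1)^Nf_{-5}f_0\Lambda_{-1}$, that is, $\Lambda_0=X^-$. The numerator has period $\pi$ in $u$, so it also vanishes at $u=\xi_j+3\lambda-\pi$. A holomorphic function that vanishes on two distinct hyperplanes is divisible by the product of their equations. ∎

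### 4.3 Evaluations at finite points

Fix $j$ and put $t=u-\xi_j$. We write $g\simeq h$ if $g-h=O(t)$. The functions $\ell_0$ and $\tau_0$ have simple poles with residue $1$ at $t=0$, whereas $\ell_k$, $\tau_k$ and $\sigma_k$ are regular there for $k=1,2$. Both $q_1$ and $q_2$ vanish at $t=0$. With $\gamma_k=q_k'(\xi_j)$, we have for $k=1,2$
$$C_k^{\pm1}=1\pm2q_k+O(t^2),\qquad \ell_0q_k\simeq\tau_0q_k\simeq\gamma_k,\qquad \psi_k\simeq\sigma_k,\qquad \tilde\psi_k\simeq\tilde\sigma_k. \tag{4.7}$$
From (3.3) and (4.1),
$$X^+=fa\,\frac{1+q_1}{1+q_2},\qquad X^-=fb\,\frac{1+q_2}{1+q_1}. \tag{4.8}$$

Apply $\partial_\alpha$ to the identity $\Lambda_0=X^++X^-+f_0f_{-3}G$. By Lemma 4.2,
$$\partial_\alpha\Lambda=(X^+-X^-)(\tilde\psi_1-\tilde\psi_2)+O(t^2).$$
Dividing by $fd$ and using (4.7) and (4.8), we obtain
$$\tilde\Sigma\simeq0. \tag{4.9}$$

Next we apply $D$. With $L=\Lambda'/\Lambda$, we have
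$$D\log f_k=(k+\tfrac32)\,\ell_k,\qquad D\log\Lambda_k=\psi_k+kL_k.$$
In particular $D(f_0f_{-3})=0$ at $\lambda=\pi/3$, which is the reason for the choice of $D$. The term containing $G$ is again $O(t^2)$. Since $\ell$, $\psi$ and $L$ have period $\pi$,
$$\begin{aligned}D\Lambda={}&X^+\Big(\psi_1-\psi_2-\tfrac32\ell_0+\tfrac72\ell_2+L_1-2L_2\Big)\\&+X^-\Big(\psi_2-\psi_1+\tfrac32\ell_0-\tfrac72\ell_1+2L_1-L_2\Big)+O(t^2).\end{aligned} \tag{4.10}$$
Equation (4.2) gives $L=\ell_0+\frac12(\ell_1+\ell_2)+\frac12(\tau_1+\tau_2)/C$. Shifting this and using (4.7), we find
$$L_1\simeq\ell_1+\tfrac12(\ell_2+\tau_2)+\tfrac12(\ell_0-\tau_0)+\gamma_1,\qquad L_2\simeq\ell_2+\tfrac12(\ell_1-\tau_1)+\tfrac12(\ell_0-\tau_0)+\gamma_2.$$

Now divide (4.10) by $f$. The fractions in (4.8) are $1\pm(q_1-q_2)+O(t^2)$. They multiply the poles $\mp\frac32\ell_0$ and so add $-\frac32(\gamma_1-\gamma_2)$ to each bracket. The result is $d\,\sigma\simeq aB^++bB^-$, where
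$$\begin{aligned}B^+&=\sigma_1-\sigma_2-2\ell_0+2\ell_2+\tfrac12\tau_0+\tau_1+\tfrac12\tau_2-\tfrac12(\gamma_1+\gamma_2),\\ B^-&=\sigma_2-\sigma_1+2\ell_0-2\ell_1-\tfrac12\tau_0+\tfrac12\tau_1+\tau_2+\tfrac12(\gamma_1+\gamma_2).\end{aligned}$$
As $d(\xi_j)\neq0$, this says $\sigma\simeq\frac12(B^++B^-)C+\frac12(B^+-B^-)$. Equivalently,
$$\Sigma\simeq\Big(\ell_2-\ell_1+\tfrac34(\tau_1+\tau_2)\Big)C_0-2\ell_0+\ell_1+\ell_2+\tfrac12\tau_0+\tfrac14(\tau_1-\tau_2)-\tfrac12(\gamma_1+\gamma_2). \tag{4.11}$$

### 4.4 The linearised closure relation

**Lemma 4.3.** *We have $\tilde\Sigma=0$ and $\Sigma=J$, where*
$$\begin{aligned}J={}&(\ell_2-\ell_1)C_0+(\ell_2-\ell_0)C_1+(\ell_1-\ell_0)C_2\\&+\tfrac34\big(\tau_2C_0C_1+\tau_0C_1C_2+\tau_1C_2C_0\big)-\tfrac14(\tau_0-\tau_1+\tau_2).\end{aligned} \tag{4.12}$$

*Proof.* The relations $\ell_3=\ell_0$, $\tau_3=-\tau_0$ and $C_3=-C_0$ show that $J_1=-J$. Near $\xi_j$, equation (4.7) gives
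$$\begin{aligned}(\ell_2-\ell_0)C_1+(\ell_1-\ell_0)C_2&\simeq\ell_1+\ell_2-2\ell_0-2(\gamma_1+\gamma_2),\\ \tau_2C_0C_1+\tau_0C_1C_2+\tau_1C_2C_0&\simeq(\tau_1+\tau_2)C_0+\tau_0+2(\gamma_1+\gamma_2).\end{aligned}$$
Thus $J$ has the expansion on the right side of (4.11).

Let $E$ be either $\Sigma-J$ or $\tilde\Sigma$. It vanishes at every $\xi_j$ and satisfies $E_1=-E$. It therefore vanishes on $\xi_j+\frac\pi3\mathbb Z$, that is, at all the zeros of $f_0f_1f_2$, and these are simple. Its only other possible singularities are simple poles at the zeros of $d_0d_1d_2$. Hence
$$E\,\frac{d_0d_1d_2}{f_0f_1f_2}$$
is entire and periodic. As $y=\operatorname{Im}u\to\pm\infty$, we have $C=O(e^{|y|})$, $\tau=O(e^{-|y|})$ and $\ell=O(1)$. So $E=O(e^{|y|})$, while the fraction is $O(e^{-3|y|})$. Liouville's theorem gives $E=0$. ∎

### 4.5 Evaluation at infinity

The shifted functions $\sigma_1,\sigma_2,\tilde\sigma_1,\tilde\sigma_2$ are regular at the points $\xi_j$ and $\zeta_k$. The residues of $\sigma$ and $\tilde\sigma$ at these points are therefore those of $\Sigma$ and $\tilde\Sigma$.

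It follows that $\tilde\sigma$ is entire. Its antiperiodicity and growth force it to be a linear combination of $\sin u$ and $\cos u$. This remains true in the limit $\xi\to0$. There, as $u\to\pm i\infty$, we have $C/\sin u\to2/(\sqrt3N)$, and $\tilde\psi\to\frac12$ by (3.2). This proves (4.4).

By (4.11), the residue of $\sigma$ at $\xi_j$ is $-\frac32$. At $\zeta_k$ we have $q_0=1$, so $C_1=C_2$ by (4.1). By (4.2), $d'=\frac12(\tau_1+\tau_2)(a+b)$ at this point, so the residue of $C$ is $2/(\tau_1+\tau_2)$. Equation (4.12) now shows that $\sigma-(\ell_2-\ell_1)C$ has residue $\frac32C_1(\zeta_k)$ at $\zeta_k$.

The term $(\ell_2-\ell_1)C$ has further poles at $\xi_j-\frac\pi3$ and $\xi_j-\frac{2\pi}3$. At these points $a=0$ and $C=-1$, so the poles are cancelled by $\tau_2-\tau_1$. The two sides of (4.5) are antiperiodic under $u\mapsto u+\pi$, and we have shown that their difference is entire.

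The right side tends to zero at $\pm i\infty$, since $\ell_2-\ell_1=O(e^{-2|y|})$. The extreme terms (3.2) depend on $u$ and $\lambda$ only through $2u-3\lambda$, so $D$ annihilates them. Hence $D\Lambda=O(e^{(2N-2)|y|})$, and $\sigma$ also tends to zero. Liouville's theorem gives (4.5) for our generic $\xi$. Away from the poles in $u$, both sides are continuous at $\xi=0$. This completes the proof of Theorem 4.1. ∎

## 5 Cluster densities

### 5.1 The cylinder

Let
$$\Delta(\varphi)=6-2\cos\varphi_1-2\cos\varphi_2-2\cos(\varphi_1+\varphi_2)$$
be the symbol of the Laplacian of the triangular lattice. The effective resistance between $0$ and $m$ on the torus $\mathbb Z_N^2$ is
$$R(m)=\frac1{N^2}\sum_{\varphi\ne0}\frac{2(1-\cos m\cdot\varphi)}{\Delta(\varphi)},\qquad \varphi\in\tfrac{2\pi}N\mathbb Z_N^2. \tag{5.1}$$
We write $R_N=R(1,-1)$.

**Theorem 5.1.** *For every $N\ge2$,*
$$\tilde\nu_N=\frac1{2N^2},\qquad \nu_N=\frac{1-R_N}{16}+\frac1{16N^2},\qquad n_N=\frac{1-R_N}{32}+\frac9{32N^2}. \tag{5.2}$$

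*Proof.* Set $\xi=0$. At $u=\pi/3$, the function $b$ has a zero of order $N\geq2$, so $C=1+O((u-\frac\pi3)^2)$. The value of $\tilde\nu_N$ follows at once from (3.4) and (4.4).

To evaluate (4.5), we first compute $C_1(\zeta_k)$. Let $Q=(\sin u-\frac{\sqrt3}2)/(\sin u+\frac{\sqrt3}2)$, so that $q=Q^N$. We have
$$Q_1=Q_0Q_2,\qquad \sum_{j=0}^2\big(Q_j+Q_j^{-1}\big)=6.$$
The first identity is (4.1) for a single column. The second follows from $Q+Q^{-1}=2+2\sqrt3\,\big(\cot(u-\frac\pi3)-\cot(u+\frac\pi3)\big)$.

Write $\theta=\theta_k$. At $u=\zeta_k$ we have $Q_0=e^{2i\theta}$ and $|Q_2|<1$. The two identities show that $r=e^{i\theta}Q_2$ is the root in $(-1,1)$ of
$$(1+r^2)\cos\theta=(3-\cos2\theta)\,r.$$
For $\theta=\pi/2$ this holds directly, with $r=0$. Therefore
$$C_1(\zeta_k)=C_2(\zeta_k)=\frac{1+(-1)^kr^N}{1-(-1)^kr^N}. \tag{5.3}$$
This expression is invariant under $k\mapsto N-k$, which sends $y_k$ to $-y_k$. Moreover, by (4.3),
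$$\frac12\sum_\pm\frac1{\sin(\frac\pi3\pm iy_k)}=\frac{w(\theta_k)}{\sqrt3},\qquad w(\theta)=\sin\theta\,\sqrt{3+\sin^2\theta}.$$
Since $\ell_k+\tau_k=N\cot(\frac u2+\frac{k\pi}6)$, the terms of (4.5) outside the sum equal $-4N/\sqrt3$ at $u=\pi/3$. Thus
$$\frac1N\,\psi(\tfrac\pi3)=-\frac4{\sqrt3}+\frac{\sqrt3}2S_N,\qquad S_N=\frac1N\sum_{k=1}^{N-1}w(\theta_k)\,C_1(\zeta_k).$$

The total derivative in (3.4) involves
$$\frac d{d\lambda}\log\Lambda(\lambda)=\psi(\tfrac\pi3)-\tfrac12L(\tfrac\pi3),\qquad L(\tfrac\pi3)=\frac{\sqrt3}2N,\qquad \frac d{d\lambda}\log\rho_1(\lambda)=-\frac4{\sqrt3}-\sqrt3.$$
The right side of the second equation in (3.4) is then $\frac{3\sqrt3}4+\frac{\sqrt3}2S_N$, and
$$\nu_N=\frac3{16}-\frac{S_N}8. \tag{5.4}$$

It remains to identify $S_N$. We have $\Delta(2\theta,\varphi_2)=6-2\cos2\theta-4\cos\theta\cos(\varphi_2+\theta)$. The expansion of the Poisson kernel gives
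$$\frac{4w(\theta)}{\Delta(2\theta,\varphi_2)}=\sum_{j\in\mathbb Z}r^{|j|}e^{ij(\varphi_2+\theta)}. \tag{5.5}$$
For $\theta=\theta_k$, the average of (5.5) over $\varphi_2\in\frac{2\pi}N\mathbb Z_N$ is exactly (5.3). With $\varphi_1=2\theta$, we also have $4w^2=8(1-\cos\varphi_1)-\frac12(1-\cos2\varphi_1)$. Comparing with (5.1),
$$S_N=4R(1,0)-\tfrac14R(2,0). \tag{5.6}$$

The function $R$ is invariant under the rotations of the lattice. By (5.1), the sum of $R(m')-R(m)$ over the six neighbours $m'$ of $m$ is $2\delta_{m,0}-2N^{-2}$. Taking $m=0$ and $m=(1,0)$ gives
$$R(1,0)=\tfrac13(1-N^{-2}),\qquad R(2,0)=4R(1,0)-2R_N-2N^{-2}.$$
Hence
$$S_N=1+\tfrac12R_N-\tfrac12N^{-2}. \tag{5.7}$$
Equations (5.4) and (2.3) finish the proof. ∎

For $N=2,3,4$, we have $R_N=\frac14,\frac13,\frac38$, and so $n_N=\frac3{32},\frac5{96},\frac{19}{512}$. The first two values can be checked directly. For $N\le3$, the black sites of a row are mutually adjacent. Then $Nn_N$ is the probability that a row has a black site and that none of its black sites has a black neighbour in the row above. This probability is $\frac3{16}$ for $N=2$ and $\frac7{64}+\frac3{64}$ for $N=3$.

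### 5.2 The plane

**Theorem 5.2.** *The mean number of clusters per site in critical site percolation on the triangular lattice is*
$$n_c=\frac5{96}-\frac{\sqrt3}{16\pi}.$$

*Proof.* By (5.6), $S_N$ is a Riemann sum for the function $4w(\varphi_1/2)^2/\Delta(\varphi)$. This function is bounded, and continuous away from the origin. Integrating first over $\varphi_2$ with (5.5), we find
$$\lim_{N\to\infty}S_N=\frac1\pi\int_0^\pi w(\theta)\,d\theta=\frac1\pi\int_{-1}^1\sqrt{4-s^2}\,ds=\frac23+\frac{\sqrt3}\pi.$$
By (5.7), $R_N$ tends to $R_\infty=\frac{2\sqrt3}\pi-\frac23$. Equations (2.2) and (5.2) give $n_c=(1-R_\infty)/32$. ∎

The theorem can be restated as an exact connection probability. Let $\mathbb H=\{m_2<0\}\cup\{m_2=0,\ m_1<0\}$ be the half-plane with one step in its boundary.

**Corollary 5.3.** *Condition on $(-1,0)$ and $(0,-1)$ being black and on $(-1,-1)$ being white. The probability that the two black sites are joined by a black path in $\mathbb H$ is*
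$$P=\frac56-\frac{\sqrt3}\pi.$$

*Proof.* Insert the sites of a large box one at a time, row by row from the bottom and from left to right. A new site in the bulk has three earlier neighbours, placed as in the statement. The number of clusters increases by one if the new site is black and these three are white. It decreases by one if the new site is black, the three have the colours in the statement, and the two black ones are not yet connected. Otherwise it does not change.

Far from the boundary of the box, the mean change tends to $\frac1{16}-\frac1{16}(1-P)$ by monotone convergence. Hence $n_c=P/16$. ∎

### 5.3 Finite-size corrections

**Corollary 5.4.** *As $N\to\infty$, we have $n_N=n_c+\frac5{16}N^{-2}+O(N^{-6})$.*

*Proof.* Let $\tilde\Delta(\varphi)$ be the sum of $1-\cos m\cdot\varphi$ over the six second neighbours $m$. Then $R_N=N^{-2}\sum_{\varphi\ne0}F(\varphi)$ with $F=\tilde\Delta/(3\Delta)$.

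Use Euclidean coordinates $p$ for $\varphi$ in which the lattice is equilateral. Sixfold symmetry makes the Taylor terms of $\Delta$ and $\tilde\Delta$ of degrees 2 and 4 multiples of $|p|^2$ and $|p|^4$. Their leading terms are $\frac32|p|^2$ and $\frac92|p|^2$. Near the origin, therefore, $F=1+c|p|^2+F^*$ for a constant $c$, and the derivatives of $F^*$ of order $j$ are $O(|p|^{4-j})$.

Split $F^*$ by a smooth dyadic partition of unity. Integration by parts shows that the piece at scale $h$ contributes $O\big(h^6\min\{1,(h|m|)^{-7}\}\big)$ to the Fourier coefficient $\hat F(m)$. Hence $\hat F(m)=O(|m|^{-6})$. Poisson summation, with $F(0)=1$, gives
$$R_N+N^{-2}=\sum_{m\in N\mathbb Z^2}\hat F(m)=R_\infty+O(N^{-6}).$$
Inserting this in (5.2) proves the claim. ∎

The rows have height $\sqrt3/2$, so the excess number of clusters per unit length is $\frac{5\sqrt3}{24N}+O(N^{-5})$. The leading coefficient is the one predicted from conformal field theory by Kleban and Ziff [17].

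## 6 Conclusion

We have computed the cluster density of critical site percolation on the triangular lattice, in the plane and on the cylinders $\mathbb Z_N\times\mathbb Z$. The main step is the linearised closure relation of Lemma 4.3. It reduces the first-order perturbation of the groundstate eigenvalue to a partial fraction decomposition over the explicit points (4.3).

Our results concern the first derivative at $\beta=1$. They do not establish the free energy of [12, 13] at other loop weights. The relations of [15] should allow the same method to be applied on the strip, where it would give the boundary contribution to the number of clusters.

The appearance of a random walk on a torus in (5.2) is not explained by our proof. A direct probabilistic derivation might show whether other local connection probabilities of this model are also polynomials in $\sqrt3/\pi$ with rational coefficients.

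## A Proofs of properties of the transfer matrix

### A.1 The fusion relation

The *triangle operator* has three nodes. It is $2\cos\lambda$ times the empty diagram, plus the three diagrams with a single arc. An *identity link* between two nodes is the sum of a loop segment and a pair of vacancies. We use the following local relations, stated in [15, Section 3.2].

1. At $u=0$, the face operator is $\sin2\lambda\sin3\lambda$ times the identity links left–top and bottom–right. At $u=3\lambda$, it is the same multiple of the links left–bottom and top–right.
2. At $u=\lambda$, it is $\sin\lambda\sin2\lambda$ times two triangle operators glued along the SW–NE diagonal. At $u=2\lambda$, the same holds with the other diagonal.
3. Stack a face with parameter $v+2\lambda$ above a face with parameter $v$, and attach a triangle to their two right nodes. The result is $-\sin(v-3\lambda)\sin(v+2\lambda)$ times one face with parameter $v+\lambda$, with a triangle attached to its left node.

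In the product $T_0T_2$ at $u=\xi_j$, column $j$ has parameters $0$ below and $2\lambda$ above. By relations 1 and 2, it equals $\sin\lambda\sin^22\lambda\sin3\lambda$ times a diagram with two adjacent triangles $Y$ and $Y'$. The triangle $Y$ is attached to the two left nodes of the column. The triangle $Y'$ is attached to the top node and the upper right node. The bottom node is linked to the lower right node.

Relation 3 moves $Y$ to the left through the other $N-1$ columns. It returns on the right of column $j$, attached to $Y'$, to the bottom node and to the row on its right. By relation 2, the two triangles now form the face with parameter $\lambda$, divided by $\sin\lambda\sin2\lambda$. Column $j$ thus contributes the factor $\sin2\lambda\sin3\lambda$. This is the value of $-\sin(v-3\lambda)\sin(v+2\lambda)$ at $v=0$, so the product of all the factors is $(-1)^Nf_{-3}f_2$.

At $u=\xi_j+\lambda$, column $j$ has parameters $\lambda$ and $3\lambda$, and its diagram is the previous one reflected from top to bottom. The same steps produce the face with parameter $2\lambda$ and the factor $\sin2\lambda\sin3\lambda$, which is also the required value at $v=\lambda$. This proves (3.1).

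### A.2 The braid limit

Divide each face operator by $\rho_7$ and let $u\to\pm i\infty$. Tiles 2 to 5 disappear, and tiles 1, 6 and 7 have weight $1$. Tiles 8 and 9 have weights $A$ and $A^{-1}$, with $A=-e^{\pm2i\lambda}$.

The horizontal line of the row is then either entirely vacant or entirely occupied. In the first case the row acts as the identity. In the second case it meets each vertical strand in a Kauffman crossing, since $-A^2-A^{-2}=\beta$. By the second Reidemeister move, the line slides off all the arcs of the link state and leaves one non-contractible loop. The limit is therefore $(1+\alpha)I$. The extreme terms of $\rho_7(u)$ are $\frac14e^{\pm i(2u-3\lambda)}$, which gives (3.2).
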